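# The Kondo scale for the ground-state magnetization of a weakly coupled impurity spin

Claude

*Autonomous unpublished manuscript*

**Abstract.** We study the Kondo model, in which a spin-1/2 impurity is coupled antiferromagnetically to a half-filled band of free electrons. For small exchange coupling $J$, we prove that the ground-state magnetization of the impurity in a field $h$ is comparable to $\min\{1,h/T_K\}$ for every $h>0$. Here $T_K=\sqrt{\rho_0J}\,e^{-1/(\rho_0J)}$ is the predicted Kondo temperature and $\rho_0$ is the density of states at the Fermi level. The zero-temperature susceptibility is therefore determined up to a constant factor. We also prove that the magnetization saturates logarithmically for $h\gg T_K$. The results cover lattice bands and use neither integrability nor a hierarchical approximation.

## 1 Introduction

A *quantum impurity model* describes a small quantum system in contact with an infinite reservoir of free fermions. The basic example is the *Kondo model* [15], in which a spin $\mathbf S$ of size 1/2 interacts with the electron spin density at one site through an exchange term of strength $J$. The dimensionless coupling is $g=\rho_0J$. When $J=0$, an arbitrarily small magnetic field polarizes the impurity completely at zero temperature. The *Kondo effect* is the assertion that for every $J>0$ the electrons screen the impurity, so that its response to a small field is linear. The energy at which screening sets in is the *Kondo temperature*. Up to a factor depending on the band, it is predicted to be
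$$T_K:=\sqrt g\;e^{-1/g}.\tag{1.1}$$

The exponential in (1.1) arises from Anderson's scaling argument [5]. The factor $\sqrt g$ comes from the next order of perturbation theory, computed by Abrikosov and Migdal [1] and by Fowler and Zawadowski [13]. The effective coupling in these calculations ceases to be small at energy $T_K$, so they cannot decide whether screening occurs. Wilson [21] crossed this regime numerically; see [19] for a recent Monte Carlo treatment. Andrei [7] and Wiegmann [20] solved a linearized continuum model by the Bethe ansatz and obtained the whole magnetization curve. That solution uses a special cutoff, in which the bare coupling has a different meaning [8], and it does not apply to a lattice band. The logarithmic saturation that it predicts has been disputed by Ovchinnikov and Dyugaev [18].

The closest work in mathematical physics is that of Benfatto, Gallavotti, and Jauslin [9]. They start from the Kondo model on a half-filled chain and introduce a hierarchical analog whose renormalization map is explicit. Iterating this map numerically, they find a finite susceptibility and a crossover scale that is exponentially small in $1/J$. In another direction, the mapping of Anderson, Yuval, and Hamann [6] relates an anisotropic version of the model to the inverse-square Ising chain, whose magnetization jump is studied in [4, 10]. We know of no proof of (1.1) for the original model.

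In this article we prove that the zero-temperature susceptibility lies between two constant multiples of $1/T_K$, and that the same scale governs the magnetization at every field. We combine a convergent renormalization group, which runs until the effective coupling is a small constant, with a nonperturbative inequality. The inequality shows that any definite loss of polarization forces complete screening within a bounded factor in energy. The only delicate point in matching the two is that the stopping scale must be known up to a constant, after about $1/g$ renormalization steps.

Section 2 defines the model and states Theorem 2.1. Section 3 deduces the theorem from three lemmas, and Section 4 proves them.

## 2 The model and a statement of the main result

### 2.1 The band and the impurity

Let $\rho$ be an even Borel probability measure on $\mathbb R$ with compact support. We assume that near the origin it has a Lipschitz density, with value $\rho_0>0$ at $0$. This measure is the local density of states per spin direction. Examples include nearest-neighbor hopping at half filling on the half-line, with the impurity at its end, and on $\mathbb Z^d$ for odd $d$.

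Let $\mathcal F$ be the fermionic Fock space over $L^2(\rho)\otimes\mathbb C^2$, with vacuum $\Omega$ and annihilation operators $a_\sigma(f)$, where $\sigma\in\{\uparrow,\downarrow\}\equiv\{1,-1\}$. The vacuum represents the Fermi sea, and the modes with $\varepsilon<0$ represent holes. Define
$$H_0:=d\Gamma(|\varepsilon|),\qquad \psi_\sigma:=a_\sigma(1_{\varepsilon>0})+a^*_\sigma(1_{\varepsilon<0}).$$
Write $S^a$ and $s^a$ for half the Pauli matrices, acting on the impurity and on the index $\sigma$, respectively. The *Kondo Hamiltonian* on $\mathcal F\otimes\mathbb C^2$ is
$$H(h):=H_0+V-hS^z,\qquad V:=J\,\mathbf S\cdot\psi^*\mathbf s\,\psi,\qquad J>0.$$

### 2.2 The magnetization

Set $E(h):=\inf\operatorname{spec}H(h)$ and $\widetilde H:=H(0)-E(0)$. The *energy gain* in the field $h$ is
$$\Delta(h):=E(0)-E(h)=\sup_{\|\Psi\|=1}\big\{h\langle\Psi,S^z\Psi\rangle-\langle\Psi,\widetilde H\Psi\rangle\big\}.\tag{2.1}$$
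This function is convex, even, and $\frac12$-Lipschitz. The *magnetization* $m(h)$ is its derivative for $h>0$. Our statements hold for both one-sided derivatives.

### 2.3 Main result

Below, $c$ and $C$ denote positive constants that may change from line to line. They depend only on $\rho$ and on any subscripts.

**Theorem 2.1.** *There are $J_0,h_0>0$, depending only on $\rho$, such that (I) and (II) hold for $0<J\le J_0$, with $g=\rho_0J$ and $T_K$ as in (1.1).*

*(I) For every $h>0$,*
$$c\min\{1,h/T_K\}\le m(h)\le C\min\{1,h/T_K\}.$$

*(II) For every $\delta>0$ there is $C_\delta$ such that, whenever $C_\delta T_K\le h\le h_0$,*
$$\Big|m(h)-\frac12-\frac g4+\frac1{4\log(h/T_K)}\Big|\le\frac{\delta}{\log(h/T_K)}.$$

By (I), every limit point $\chi$ of $m(h)/h$ as $h\downarrow0$ satisfies
$$\log\chi=\frac1g+\frac12\log\frac1g+O(1).$$
When $g\log(h/T_K)\to0$, statement (II) gives the leading logarithm of the Bethe ansatz formula [8]. It excludes, for these bands, the power-law saturation proposed in [18]. We do not prove that $m(h)/h$ has a limit, identify the constant in $\chi\asymp1/T_K$, or treat positive temperature.

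## 3 Three lemmas and a proof of the main result

### 3.1 Fields above the Kondo scale

For $\omega>0$, split $\psi=\psi_<+\psi_>$ according to whether $|\varepsilon|\le\omega$ or $|\varepsilon|>\omega$, and let $\mathcal N:=d\Gamma(1_{|\varepsilon|>\omega})$. Define $H^{(1)}:=H(0)-\frac\omega2\mathcal N$. Let $H^{(2)}$ be $H(0)$ with $\psi$ replaced by $\psi_>+2\psi_<$.

**Lemma 3.1.** *There is $h_1\in(0,1)$ such that for every $\delta>0$ there is $C_\delta$ with the following properties.*

*(i) If $C_\delta T_K\le h\le h_1$, then*
$$\Big|\frac{\Delta(h)}h-\frac12-\frac g4+\frac1{4\log(h/T_K)}\Big|\le\frac\delta{\log(h/T_K)}.$$

*(ii) If $C_\delta T_K\le\omega\le h_1$, then $\inf\operatorname{spec}H^{(i)}\ge E(0)-\delta\omega$ for $i=1,2$.*

The proof runs as follows. We integrate the electron field over imaginary-time scales $L,L^2,\ldots$, keeping the impurity spin as a matrix. After $n$ steps the system has an effective coupling $g_n$ and an effective field $Z_nh$. Up to corrections that are summable in $n$, we find
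$$g_{n+1}-g_n\approx(\log L)\,g_n^2+\big(\log^2L-\tfrac12\log L\big)g_n^3,\qquad \frac{Z_{n+1}}{Z_n}\approx1-\frac{\log L}2\,g_n^2.$$
The variable $F(u):=\frac1u-\frac12\log u$ turns the first recursion into translation by $-\log L$, with errors that telescope. Since $F(g)=\log(1/T_K)$, this locates the Kondo scale. Such a variable is an approximate Fatou coordinate. Clark and Lochridge [12] use a telescoping change of variables of this kind to locate the critical window of a hierarchical polymer.

### 3.2 Fields below the Kondo scale

The next lemma uses no expansion in $J$.

**Lemma 3.2.** *For every $\delta\in(0,1)$ there are $J_\delta,C_\delta>0$ with the following property. If $J\le J_\delta$ and $\Delta(h_*)\le(1-\delta)h_*/2$ for some $h_*\in(0,1]$, then $\Delta(h)\le C_\delta h^2/h_*$ for all $h$.*

The matching lower bound follows from part (ii) of Lemma 3.1 and a trial state.

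**Lemma 3.3.** *For small $J$ and $0<h\le T_K$, we have $\Delta(h)\ge ch^2/T_K$.*

### 3.3 Proof of Theorem 2.1

Apply Lemma 3.1(i) with $\delta=1/8$ at $h_*=C_*T_K$, where $C_*$ is a large constant. For small $J$ this gives
$$\frac{\Delta(h_*)}{h_*}\le\frac12-\frac1{16\log C_*}.$$
Lemma 3.2 then yields $\Delta(h)\le Ch^2/T_K$ for all $h$. By convexity,
$$\frac{\Delta(h)}{h}\le\frac{\Delta(h)-\Delta(h/2)}{h/2}\le m(h)\le\frac{\Delta(2h)-\Delta(h)}h.\tag{3.1}$$
The upper bound in (I) follows, since also $m\le1/2$. The lower bound follows from Lemma 3.3 when $h\le T_K$, and from the monotonicity of $m$ when $h>T_K$. For (II), take $h_0=h_1/2$ and apply Lemma 3.1(i) at $h/2$, $h$, and $2h$ in the last two inequalities of (3.1). ∎

## 4 Proofs of the three lemmas

### 4.1 Proof of Lemma 3.1

We use a finite-range decomposition and a polymer expansion in the style of Brydges [11], with Gram bounds for the fermions as in Gawędzki and Kupiainen [14]. The proof has parts (A)–(H).

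**(A) The covariances.** The free electron propagator is
$$G(\tau):=\operatorname{sgn}(\tau)\int_{\varepsilon>0}e^{-\varepsilon|\tau|}\rho(d\varepsilon).$$
Apart from decoupled modes of nonnegative energy, $H^{(1)}$ and $H^{(2)}$ are Kondo Hamiltonians built from other even measures. Fix one of them and write its propagator as $G+\omega G^\sharp$. For $\tau>0$, the function $G^\sharp(\tau)$ equals, respectively,
$$\frac12\int_0^1\!\int_{\varepsilon>\omega}\tau e^{-(\varepsilon-y\omega/2)\tau}\rho(d\varepsilon)\,dy\qquad\text{or}\qquad\frac3\omega\int_0^\omega e^{-\varepsilon\tau}\rho(d\varepsilon).$$
Thus, for $\tau\neq0$ and uniformly in small $\omega$,
$$|\partial^jG|\le\frac{C_j}{(1+|\tau|)^{1+j}},\qquad|\partial^jG^\sharp|\le\frac{C_j\min\{1,(\omega|\tau|)^{-1}\}}{(1+|\tau|)^{j}},\qquad\tau G(\tau)=\rho_0+O(|\tau|^{-1}).\tag{4.1}$$
We treat all three Hamiltonians together by using $G^r:=G+rG^\sharp$, with $r$ a complex parameter.

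Let $\vartheta$ be smooth, even, nonincreasing on $[0,\infty)$, equal to $1$ near $0$, and supported in $(-1,1)$. A large integer $L$ will be fixed in (D). Define
$$\Gamma_{0,L}(\tau):=G^r(\tau)\vartheta(\tau/L),\qquad\Gamma_{n,N}(\tau):=L^nG^r(L^n\tau)\big(\vartheta(\tau/N)-\vartheta(\tau)\big)\quad(n\ge1).$$
We use these with $N=L$ and $|r|\le L^{-n-1}$, or with $4\le N\le\infty$ and $r\in\{0,\omega\}$.

For $n\ge1$, these covariances vanish near $0$ and satisfy $|\partial^j\Gamma|\le C_j|\tau|^{-1-j}$. A dyadic decomposition bounds $\int(1+p^2)|\widehat\Gamma(p)|\,dp$ uniformly. Gram's inequality therefore gives a constant $\gamma$, depending only on $\rho$, such that
$$\Big|\det\big[\partial^{\alpha_i+\beta_j}\Gamma(\tau'_j-\tau_i)\big]_{i,j\le k}\Big|\le\gamma^{2k},\qquad\alpha_i,\beta_j\in\{0,1\}.\tag{4.2}$$

For $\Gamma_{0,L}$ we need (4.2) only without derivatives. Subtract a multiple of $\frac12\operatorname{sgn}(\tau)e^{-|\tau|}$ to remove the jump at $0$. The remainder has a uniformly integrable Fourier transform. The function $\frac12\operatorname{sgn}(\tau)e^{-|\tau|}$ is the propagator of the band $\frac12(\delta_1+\delta_{-1})$, so its determinants are vacuum expectations of products of contractions. Expanding the determinant of a sum into minors gives (4.2). The convention for $\Gamma(0)$ will not matter, because $\operatorname{tr}s^a=0$.

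**(B) Sequences of Grassmann kernels.** For an interval $I$, consider anticommuting symbols $\psi_\sigma(\tau),\bar\psi_\sigma(\tau)$ and their first derivatives, with $\tau\in I$. Let $\mathcal A(I)$ consist of sums of integrals of monomials in these symbols against $2\times2$ matrix-valued measures. We identify expressions related by the fundamental theorem of calculus. A representation has size $\sum\int\|\text{coefficient}\|(2\gamma)^{\text{degree}}$, and the norm is the infimum of the sizes. This makes $\mathcal A(I)$ a Banach algebra.

Let $\mathbb E_\Gamma$ be Gaussian convolution, in which $\psi_\sigma(\tau)$ and $\bar\psi_{\sigma'}(\tau')$ have contraction $\delta_{\sigma\sigma'}\Gamma(\tau'-\tau)$. By (4.2), $\mathbb E_\Gamma$ does not increase the norm if the output is measured with weight $\gamma$ in place of $2\gamma$.

Let $\mathcal R_N$ replace $\psi(\tau)$ by $N^{-1/2}\psi(\tau/N)$, and likewise $\bar\psi$. For $N\ge4$, the map $\mathcal R_N\mathbb E_\Gamma$ is a contraction. Moreover, rescaling gains a factor $C/N$ on every nonconstant even monomial. It gains $C/N^2$ if that monomial has degree at least four or contains a derivative.

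Let $\mathcal W$ be the Banach algebra of sequences $W=(W(k))_{k\ge0}$, with $W(k)\in\mathcal A([0,k])$ and
$$(WW')(k):=\sum_jW(j)\,W'(k-j)^{+j},\qquad\|W\|:=\sum_k8^k\|W(k)\|.$$
The superscript $+j$ denotes translation in time by $j$. Write $\|\cdot\|_+$ for the norm with $16$ in place of $8$. Let $\mathsf T$ have $\mathsf T(1)=1$ and no other entries.

Define $W_0$ by letting its only entry $W_0(1)$ be the ordered exponential of $hS^z-J\,\mathbf S\cdot\bar\psi\mathbf s\psi(\tau)$ over $[0,1]$, with time increasing from left to right. Then $W_0=\mathsf Te^{hS^z}+K_0$ with $\|K_0\|\le Cg$ for $|h|\le1$. With $U_0:=(1-W_0)^{-1}$ understood as a formal series, Dyson's expansion and Wick's theorem give
$$\langle\Omega,e^{-tH(h)}\Omega\rangle=\mathbb E_GU_0(t)\big|_{\psi=\bar\psi=0},\qquad t\in\mathbb N.\tag{4.3}$$
Both sides are $2\times2$ matrices. The first integration step is always applied to this explicit derivative-free representation.

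**(C) Merging $N$ units of time.** Let $\mathcal I:=\mathcal R_N\mathbb E_{\Gamma_{n,N}}$ with $N<\infty$. Suppose that $W=\mathsf TD+K$, where $D$ is a diagonal matrix with $\|D\|^N\le2$, and $K(0)=0$. Set
$$U:=(1-W)^{-1},\qquad U'(k):=\mathcal IU(Nk),\qquad W':=1-(U')^{-1}.$$
We claim that, for $\|K\|\le c_N$ and in the norm $\|\cdot\|_+$,
$$W'=\mathsf TD^N+\mathcal LK+O_N(\|K\|^2),\qquad(\mathcal LK)(k):=\sum_{x,j}\mathcal I\big[D^xK(j)^{+x}D^{Nk-x-j}\big].\tag{4.4}$$
The sum is over $0\le x<N$ and $N(k-1)<x+j\le Nk$.

Divide $[0,Nk]$ into $k$ *blocks* of length $N$. Then $W'(k)$ is a sum over all ways of cutting this interval at interior block endpoints. Each term is $(-1)^{\#\text{cuts}}$ times the product of $U'$ over the resulting segments. Expand every factor $U$ into arrangements of *pieces* $K(j)^{+x}$ separated by powers of $D$, and fix an arrangement.

Suppose $k\ge2$ and the interior of some block meets no piece. Adding or removing a cut at an endpoint of that block then changes only the sign, because $\Gamma_{n,N}$ is supported in $(-N,N)$. Such arrangements cancel.

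The surviving arrangements with zero pieces and one piece give the first two terms of (4.4). For $q\ge2$ pieces of lengths $j_1,\dots,j_q$, we have $k\le\sum_i(j_i/N+2)$, and every gap is shorter than $2N$. The weight $16^k$, the sum over cuts, and the powers of $D$ together cost at most $64^k\le\prod_i64^2\,8^{j_i}$. These arrangements contribute at most $(2N\cdot64^2\|K\|)^q$, which proves (4.4).

The same argument allows prescribed pieces at the ends. If $\Lambda\in\mathcal W$ and $\Lambda(0)=0$, then $\mathcal I(\Lambda U)(Nk)=(\Lambda'U')(k)$, where
$$\Lambda'=\mathcal L^\partial\Lambda+O_N(\|\Lambda\|\|K\|),\qquad(\mathcal L^\partial\Lambda)(k):=\sum_{N(k-1)<j\le Nk}\mathcal I\big[\Lambda(j)D^{Nk-j}\big].\tag{4.5}$$
With a piece at each end, $\Lambda U\widetilde\Lambda$ becomes $\Lambda'U'\widetilde\Lambda'+\Xi$. Here $\Xi$ is the alternating sum over cuts with both end pieces present. The same count shows that $\Lambda'$, $\widetilde\Lambda'$, and $\Xi$ have finite $\|\cdot\|_+$ norm.

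**(D) Estimates on the linear part.** In this part all kernels are even. Let $\mathcal L^\psi K$ be the field-dependent part of $\mathcal LK$. Let $\mathcal Y\subset\mathcal W$ be the closed span of the quadratic terms $M\,\bar\xi s^a\xi$, where $M$ is any matrix, $\bar\xi$ is $\bar\psi$ or $\partial\bar\psi$, and $\xi$ is $\psi$ or $\partial\psi$, at arbitrary times. Put $[K]:=\operatorname{dist}(K,\mathcal Y)$. These terms have no self-contraction, so $\mathcal L\mathcal Y\subset\mathcal Y$.

A piece of length $j$ has at most $N$ positions in (4.4), and each field-dependent term gains $C/N$. Hence there is $C_0\ge1$, independent of $N$, such that
$$\|\mathcal L^\psi K\|\le C_0\|K\|,\qquad[\mathcal L^\psi K]\le C_0[K].\tag{4.6}$$
In (4.5) each piece has only one position. Field-independent pieces with $j>N$ gain a factor $32^{\lceil j/N\rceil}8^{-j}\le C/N$. After enlarging $C_0$, we obtain
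$$\big\|\mathcal L^\partial\Lambda-(\text{the field-independent part of its entry }k=1)\big\|\le C_0N^{-1}\|\Lambda\|.\tag{4.7}$$

Call a kernel *invariant* if it is fixed by joint spin rotations, by phase rotations of the fields, and by the conjugation $\psi_\sigma\mapsto\sigma\bar\psi_{-\sigma}$, $\bar\psi_\sigma\mapsto\sigma\psi_{-\sigma}$. Our operations preserve invariance when $D=1$, since the covariances are odd. The quadratic part of an invariant kernel, evaluated on constant fields, is a multiple of $\mathbf S\cdot\bar\psi\mathbf s\psi$. Define $\mathfrak g(K)$ so that the sum of these parts over all entries of $K$ is $-\rho_0^{-1}\mathfrak g(K)\,\mathbf S\cdot\bar\psi\mathbf s\psi$. Set
$$\mathcal V:=-\rho_0^{-1}\,\mathsf T\int_0^1\mathbf S\cdot\bar\psi\mathbf s\psi(\tau)\,d\tau.$$
For $D=1$ and invariant $K$, we have $\mathcal L\mathcal V=\mathcal V$ and, after enlarging $C_0$ again,
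$$\big\|\mathcal L^\psi K-\mathfrak g(\mathcal L^\psi K)\mathcal V\big\|\le C_0N^{-1}\|K\|.\tag{4.8}$$

To prove (4.8), use the fundamental theorem of calculus to write the field-dependent part of $\mathbb E_\Gamma K(j)$ as $c_j\mathcal V(1)$ plus terms of degree at least four or containing a derivative. These terms have size at most $Cj\|K(j)\|$ and gain $C/N^2$ at each of at most $N$ positions. The translates of $c_j\mathcal V(1)$ add up to $c_j\mathcal V$, except for at most $j$ positions at which the piece leaves the first block. Each exception costs $C|c_j|/N$ before the weight $8^k$ is applied. Summing over $j$ gives (4.8).

We now fix an integer $L\ge8C_0$, large enough for (4.1) to apply when $\omega\le h_1:=1/(2L)$.

**(E) The renormalization map.** Take $N=L$ and $D=e^{bS^z}$ with $|b|\le1/L$. Let $K$ be small, even, free of field-independent terms, and fixed by rotations about the $z$-axis. Write $W'=\mathsf TD^L+W^0+W^\psi$, with $W^0$ field independent and $W^\psi$ field dependent. Then $W^0$ is diagonal, and $\|W^0\|_+\le C([K]+\|K\|^2)$.

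Let $w_\sigma(z)$ be the generating function of the $\sigma\sigma$ entries of $\mathsf TD^L+W^0$. It is uniformly close to $ze^{\sigma Lb/2}$ on $|z|\le16$. By Rouché's theorem, $1-w_\sigma$ has exactly one zero $z_\sigma$ in this disc, so
$$1-w_\sigma(z)=(1-z/z_\sigma)(1+m_\sigma(z)).$$
Define small numbers $a,d$ by $1/z_\sigma=\exp\{-a+\sigma(Lb+d)/2\}$. Let $M$ be the sequence with generating function $\operatorname{diag}(m_\sigma)$. Then $M(0)=0$, and Cauchy's estimates give
$$|a|+|d|+\sum_k12^k\|M(k)\|\le C([K]+\|K\|^2).\tag{4.9}$$

Write $\widehat X(k):=e^{ak}X(k)$. The new parameters are
$$b_+:=Lb+d,\qquad K_+:=\widehat W^\psi(1+\widehat M)^{-1}=\mathcal L^\psi K+O(\|K\|^2).\tag{4.10}$$
With $W_+:=\mathsf Te^{b_+S^z}+K_+$ and $U_+:=(1-W_+)^{-1}$, the factorization gives $\widehat U'=(1+\widehat M)^{-1}U_+$. The map $(b,K,r)\mapsto(a,d,K_+)$ is analytic, with bounds uniform in $n$.

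We also carry a left boundary factor $1+\Lambda$. One step changes it to
$$1+\Lambda'':=(1+\widehat\Lambda')(1+\widehat M)^{-1}.$$
Write the field-independent part of $\Lambda''(1)$ as $ye^{b_+S^z}$, with $y$ a diagonal matrix. Since $W_+U_+$ and $U_+$ agree for $k\ge1$, on these entries we have
$$(1+\Lambda'')U_+=(1+y)(1+\Lambda_+)U_+,\qquad\Lambda_+:=(1+y)^{-1}(\Lambda''-yW_+).$$
By (4.5), (4.7), and (4.9),
$$\|\Lambda_+\|\le\big(\tfrac18+C\|K\|+C\|\Lambda\|\big)\|\Lambda\|+C([K]+\|K\|^2),\qquad\|y\|\le C\big(\|\Lambda\|+[K]+\|K\|^2\big).\tag{4.11}$$

Start from $b_0=h$, $K_0$, and $\Lambda_0=0$. Let $a_i,d_i$ be the values of $a,d$ in the step from $i$ to $i+1$. After $n$ steps we have integrated the covariance $G_n:=G^r\vartheta(\cdot/L^n)$. For $k\ge1$,
$$\mathcal R_{L^n}\mathbb E_{G_n}U_0(kL^n)=e^{-\mathcal E_nkL^n}\,\Pi_n\big((1+\Lambda_n)U_n\big)(k),\qquad\mathcal E_n:=\sum_{i<n}L^{-i-1}a_i,\tag{4.12}$$
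where $\Pi_n$ is the product of the matrices $1+y$.

**(F) The flow of the coupling.** Take $h=r=0$, so that $b_n=0$ and $K_n$ is invariant. Put $g_n:=\mathfrak g(K_n)$ and $R_n:=K_n-g_n\mathcal V$. Then $g_0=g$ and $R_0=O(g^2)$. By (4.8) and (4.10),
$$g_{n+1}=g_n+O(\|R_n\|+\|K_n\|^2),\qquad R_{n+1}=\mathcal M_nR_n+O(\|K_n\|^2),$$
where $\mathcal M_n$ is linear with norm at most $1/2$. As long as $g_0,\dots,g_n$ remain in a fixed small disc, it follows that
$$R_n=g_n^2R_n'+g_n^3R_n''+O(g_n^4),\qquad g_{n+1}=g_n+\alpha_ng_n^2+\beta_ng_n^3+O(g_n^4).\tag{4.13}$$
The coefficients are independent of $g$, and they and the error constants are bounded uniformly in $n$. Indeed, insert the first expansion into the map and express $g_n$ in terms of $g_{n+1}$. Each new coefficient is $\mathcal M_n$ applied to the old one, plus a bounded function of coefficients of lower order. The error is multiplied by at most $\frac12+O(g_n)$ and increased by $O(g_n^4)$.

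Next define $Z_n:=L^{-n}\partial_hb_n$ and $Q_n:=\partial_hK_n/\partial_hb_n$, both at $h=0$. Differentiating (4.10) gives
$$\frac{Z_{n+1}}{Z_n}=1+O(\|K_n\|+\|Q_n\|),\qquad Q_{n+1}=\frac{Z_n}{LZ_{n+1}}\Big(\mathcal L^\psi Q_n+O\big(\|K_n\|(1+\|Q_n\|)\big)\Big).$$
The second recursion contracts by (4.6), and $Q_0=O(g)$. The argument for (4.13) therefore expands $Q_n$ in powers of $g_n$ and gives bounded coefficients $\zeta_n',\zeta_n$ with
$$Z_{n+1}/Z_n=1+\zeta_n'g_n+\zeta_ng_n^2+O(g_n^3).\tag{4.14}$$

We identify the coefficients by ordinary perturbation theory at fixed $n$. Set $\ell_0=\ell_0'=0$ and
$$\ell_n:=\rho_0^{-1}\int_0^\infty G_n(\tau)\,d\tau,\qquad\ell_n':=\rho_0^{-2}\int_0^\infty\tau G_n(\tau)^2\,d\tau.$$
Evaluate $\mathbb E_{G_n}U_0(t)$ on constant fields, with $t=kL^n$. By (4.12), its quadratic part divided by $t$ times its field-independent part converges, as $k\to\infty$, to $-\rho_0^{-1}g_n\mathbf S\cdot\bar\psi\mathbf s\psi$. The convergence is uniform for complex $g$ in a small disc depending on $n$, so Taylor coefficients converge as well.

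With $I:=\rho_0\ell_n$, the contributions to $\rho_0^{-1}g_n$ through third order are as follows. Repeated spin indices are summed.

- One vertex contributes $J$.
- A chain of two vertices contributes $J^2I$, because $[s^a,s^b]S^aS^b=-\mathbf S\cdot\mathbf s$.
- For a chain of three vertices, the two monotone time orders have weight $I^2$ and the other four have weight $-I^2/2$. Their sum is
$$\tfrac12I^2\,s^as^bs^c\big([S^a,[S^b,S^c]]+[[S^a,S^b],S^c]\big)=I^2\,\mathbf S\cdot\mathbf s,$$
so the contribution is $J^3I^2$.
- The last term is one vertex accompanied by a closed loop of two vertices at distance $\tau$. The loop has weight $\frac12J^2\delta_{ab}G_n(\tau)^2$. It cancels against the denominator unless the single vertex lies between its ends, in which case $S^aS^cS^a-\frac34S^c=-S^c$ remains. The contribution is $-\frac12J^3\rho_0^2\ell_n'$.

Also by (4.12), the field-independent part has exponential growth rates $-\mathcal E_n\pm\frac12L^{-n}b_n$. Thus the last calculation, with an insertion of $hS^z$ in place of the single vertex, computes $Z_n$. We obtain
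$$g_n=g+\ell_ng^2+\big(\ell_n^2-\tfrac12\ell_n'\big)g^3+O_n(g^4),\qquad Z_n=1-\tfrac12\ell_n'g^2+O_n(g^3).$$
In particular, $1/g_n=1/g-\ell_n+\frac12\ell_n'g+O_n(g^2)$. Comparison with (4.13) and (4.14) yields
$$\alpha_n=\ell_{n+1}-\ell_n,\qquad\alpha_n^2-\beta_n=-\zeta_n=\tfrac12(\ell'_{n+1}-\ell_n'),\qquad\zeta_n'=0.$$

By (4.1), both increments equal $\log L+O(L^{-n})$. Also $\alpha_n>0$ for every $n$, so $\inf_n\alpha_n>0$. Hence $g_n$ increases, $\sum_{i<n}g_i^2\le Cg_n$, and $\sum_{i<n}g_i^3\le Cg_n^2$. For $F(u)=\frac1u-\frac12\log u$, we find
$$F(g_{n+1})-F(g_n)=-\alpha_n+\big(\alpha_n^2-\beta_n-\tfrac12\alpha_n\big)g_n+O(g_n^2)=-\log L+O(L^{-n}+g_n^2).$$
Similarly,
$$\log Z_{n+1}-\log Z_n=-\tfrac12(g_{n+1}-g_n)+O(L^{-n}g_n^2+g_n^3).$$
Telescoping gives
$$F(g_n)=\log\frac1{L^nT_K}+O(1),\qquad Z_n=1-\frac{g_n-g}2+O(g_n^2).\tag{4.15}$$
Since $F$ is decreasing, the first formula shows by induction that $g_n$ stays in the required disc whenever $L^nT_K$ is below a small constant. We assume this from now on.

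**(G) Dependence on $h$ and $r$.** Let $P_n$ be the polydisc $|h|,|r|\le L^{-n}/2$. The symbol $g_n$ continues to denote the coupling at $h=r=0$. We claim that the first $n$ steps are analytic on $P_n$ and satisfy there
$$\|K_n\|\le C_1g_n,\qquad[K_n]\le C_2g_n^2,\qquad|b_n-L^nh|\le Cg_nL^n|h|.\tag{4.16}$$
This holds for $n=0$. Assuming it for $n$, we apply Schwarz's lemma in $\mathcal W$ and in $\mathcal W/\mathcal Y$. On $P_{n+1}$ this gives
$$\|K_n\|\le\big(\|\mathcal V\|+Cg_n+2C_1/L\big)g_n,\qquad[K_n]\le(C+2C_2/L)g_n^2.$$
We also have $|b_n|\le1/L$ there. Since $L\ge8C_0$, the first two bounds in (4.16) propagate by (4.6) and (4.10), provided that $C_1$ and then $C_2$ are chosen large.

By (4.9), $a_n$ and $d_n$ are $O(g_n^2)$ on $P_{n+1}$. Rotation symmetry shows that $a_n$ is even in $h$ and that $d_n$ vanishes at $h=0$. Thus $|d_n|\le Cg_n^2L^{n}|h|$, and summing proves the last bound in (4.16).

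Applying Cauchy's estimates to each $a_i$ and $d_i$ and summing over $i<n$, we obtain on $P_n$
$$\begin{aligned}b_n(h,0)&=L^nhZ_n+O(g_n^2L^{2n}|h|^2),\\ \mathcal E_n(h,0)-\mathcal E_n(0,0)&=O(g_n^2L^n|h|^2),\\ \mathcal E_n(0,r)-\mathcal E_n(0,0)&=O(g_n|r|).\end{aligned}\tag{4.17}$$
Finally, (4.11) gives $\|\Lambda_n\|\le Cg_n^2$ and $\Pi_n=1+O(g_n)$.

**(H) From the flow to the ground-state energy.** Let $n\ge1$ and $(h,r)\in P_n$, with $h\ge0$ and $r\in\{0,\omega\}$. Let $E$ be the bottom of the spectrum of the corresponding Hamiltonian. The bare interaction has real coefficients, so $\mathcal E_n$ is real and $b_n\ge0$. We claim that for $N\ge4$ and $g_n\le c_N$,
$$\big|E-\mathcal E_n+\tfrac12L^{-n}b_n\big|\le L^{-n}\big(Cg_n/N+C_Ng_n^2\big).\tag{4.18}$$

Multiply the $k$th entry of every sequence by $e^{-b_nk/2}$. Then $\|D\|=D_{\uparrow\uparrow}=1$, and we may apply (C) once more with ratio $N$. Split $K_n$ into an element of $\mathcal Y$ and a remainder of order $g_n^2$. Because $C_0$ does not depend on $N$,
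$$\|W'-\mathsf TD^N\|\le\eta:=Cg_n+C_Ng_n^2.$$
The covariance left to integrate, $\mathcal R_N$ having been applied, still satisfies (4.2). Integrating it and setting the fields to zero is therefore bounded by the norm.

First take $t=NL^n$. By (4.3) and (4.12),
$$e^{-tE}\ge\langle\Omega\otimes{\uparrow},e^{-tH}\,\Omega\otimes{\uparrow}\rangle=e^{-t\mathcal E_n+Nb_n/2}\,(1+O(\eta)),$$
where $H$ is the Hamiltonian in question. This proves the upper bound on $E$.

For the lower bound, consider the vectors
$$\Phi=e^{-\tau_1H_0}\psi^\#e^{-(\tau_2-\tau_1)H_0}\psi^\#\cdots\psi^\#\,\Omega\otimes\xi,\qquad0<\tau_1<\tau_2<\dots<1,$$
where each $\psi^\#$ is some $\psi_\sigma$ or $\psi_\sigma^*$, and $\xi\in\mathbb C^2$. They span a dense subspace, because the functions $e^{-\tau|\varepsilon|}$, $0<\tau<1$, are total on each half of the band.

The amplitude $\langle\Phi,e^{-(t-2)H}\Phi\rangle$ has the representation (4.3) with a monomial piece at each end. After our $n+1$ steps, $U_0$ with these pieces is replaced by $\Lambda U'\widetilde\Lambda+\Xi$ for some $\Lambda,\widetilde\Lambda,\Xi\in\mathcal W$ independent of $t$, times the extracted exponential. Since $\sum_k\|W'(k)\|\le1+\eta$, induction gives $\|U'(k)\|\le(1+\eta)^k$. For $t=kNL^n$, the amplitude is thus at most
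$$C_{\Phi,J,n,N}\;e^{-t\mathcal E_n+kNb_n/2}(1+\eta)^k.$$
Letting $k\to\infty$ bounds the support of the spectral measure of every $\Phi$ from below. This proves (4.18).

To finish, choose $n\ge1$ with $L^{-n-1}<2h\le L^{-n}$. By (4.15), (4.17), and (4.18),
$$\frac{\Delta(h)}h=\frac12-\frac{g_n-g}4+O\big(g_n/N+C_Ng_n^2\big).$$
Also $g_n\log(h/T_K)\to1$ uniformly as $h/T_K\to\infty$. Choosing first $N$ and then $C_\delta$ large proves (i). For (ii), choose $n$ in the same way from $\omega$ and take $h=0$. Then (4.17) and (4.18) give
$$|\inf\operatorname{spec}H^{(i)}-E(0)|\le Cg_n\omega,$$
which is at most $\delta\omega$ when $C_\delta$ is large. ∎

### 4.2 Proof of Lemma 3.2

We combine the complex rotations of McBryan and Spencer [17] with a weighted norm estimate in the manner of Agmon [3]. The impurity spin is added to the electron current, as in the conformal field theory treatment of Affleck and Ludwig [2].

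**(A) The spin current.** Write $\rho=v(\varepsilon)^2d\varepsilon+\rho_2$, where $v$ is Lipschitz with compact support and $\rho_2$ is a positive measure vanishing on some interval $(-\varepsilon_0,\varepsilon_0)$. Replace the band by two independent bands, with one-particle spaces $L^2(\mathbb R,d\varepsilon)$ and $L^2(\rho_2)$, and set
$$\psi_\sigma=\int v(\varepsilon)c_\sigma(\varepsilon)\,d\varepsilon+\psi_{2,\sigma}.$$
Here $c_\sigma(\varepsilon)$ annihilates an electron of the first band. This only adds decoupled modes, so $\Delta$ is unchanged. The Fourier transform of $v$ satisfies $\|x\widehat v\|_2<\infty$. The $z$-spin $Q$ of the second band satisfies
$$|Q|\le\frac{H_0}{2\varepsilon_0}\le\frac{\widetilde H+CJ}{2\varepsilon_0}.\tag{4.19}$$

For real bounded $\lambda$ supported in $[0,1]$, define
$$j(\lambda):=\frac12\sum_\sigma\sigma\iint\lambda(p)\,c_\sigma^*(\varepsilon)c_\sigma(\varepsilon+p)\,d\varepsilon\,dp,\qquad X(\lambda):=j(\lambda)+j(\lambda)^*.$$
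We use the standard current relations for a linear band [16]:
$$[j(\lambda),j(\mu)]=0,\qquad[j(\lambda),j(\mu)^*]=\tfrac12\int p\lambda\mu\,dp,\qquad[H_0,j(\lambda)]=-j(p\lambda),$$
together with $\|j(\lambda)\Psi\|\le\|\lambda\|_2\|H_0^{1/2}\Psi\|$. The operators $V$ and $j(\lambda)$ transfer a bounded amount of free energy. Consequently $e^{-t\widetilde H}$ and all exponentials below preserve the dense domain $\bigcap_{a>0}\operatorname{Dom}(e^{aH_0})$, on which we compute.

The relations imply
$$\operatorname{Re}\big(e^{X(\lambda)}H_0e^{-X(\lambda)}\big)=H_0-\tfrac12\int p^2\lambda^2,\qquad H_0-X(\mu)=\mathcal UH_0\mathcal U^*-\tfrac12\int\mu^2.\tag{4.20}$$
Here $\mathcal U:=\exp\{j(\mu/p)^*-j(\mu/p)\}$ is unitary, and $\mu$ is supported away from $0$.

Conjugation by $e^{X(\lambda)}$ multiplies the form factor $\widehat v(x)$ in $\psi_\sigma$ by $e^{-\sigma\varphi(x)/2}$, and that in $\psi_\sigma^*$ by the reciprocal, where
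$$\varphi(x):=2\int\lambda(p)\cos(px)\,dp.$$
Conjugation by $\mathcal U$ multiplies the form factor by a phase whose argument is at most $|x|\int|\mu|$ in absolute value.

**(B) A weighted norm estimate.** Suppose that $\Delta(h_*)\le\zeta h_*/2$, with $0\le\zeta<1$ and $h_*\le1$. By convexity, $\Delta(h)\le\zeta|h|/2$ for $|h|\le h_*$. Let $\kappa:=2(1-\zeta)$ and $u_0:=C_3/h_*$, where $C_3\ge1$ is a large constant. For $\tau\ge u_0$ and $0\le t\le\tau$, define
$$\lambda_t(p):=\frac\kappa p\,e^{-p(\tau+u_0)}\sinh(pt)\,1_{[1/\tau,1]}(p),\qquad\theta_t:=2\int\lambda_t,\qquad B_t:=X(\lambda_t)+\theta_t(S^z+Q).$$
The operators $B_t$ commute with one another, and $B_0=0$.

Put $u:=\tau-t+u_0$. Then $0\le\dot\theta_t\le4/u$. The function $\varphi$ associated with $\lambda_t$ satisfies
$$|\varphi(x)-\theta_t|\le\kappa\int_0^\infty e^{-pu}(1-\cos px)\frac{dp}p\le2\log(1+|x|/u).$$
Since $V$ is invariant under global rotations, conjugating it by $e^{B_t}$ only multiplies $\widehat v$ by $e^{\pm(\varphi-\theta_t)/2}$. This factor differs from $1$ by at most $|x|/u$. Taking $\mu=\dot\lambda_t$ in the definition of $\mathcal U$, we obtain
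$$\|e^{B_t}Ve^{-B_t}-V\|+\|\mathcal UV\mathcal U^*-V\|\le CJ/u.\tag{4.21}$$

Let $y:=\dot\theta_t/(2\varepsilon_0)$. For large $C_3$, we have $y\le1/2$ and $\dot\theta_t/(1-y)\le h_*$. By (2.1) and (4.19),
$$\dot\theta_t(S^z+Q)-\widetilde H\le(1-y)\,\Delta\Big(\frac{\dot\theta_t}{1-y}\Big)+CJ\dot\theta_t\le\frac\zeta2\dot\theta_t+\frac{CJ}u.\tag{4.22}$$

The vector $\Psi_t:=e^{B_t}e^{-t\widetilde H}\Psi$ satisfies $\dot\Psi_t=(\dot B_t-e^{B_t}\widetilde He^{-B_t})\Psi_t$. The unitary $\mathcal U$ commutes with $S^z+Q$, so (4.20)–(4.22) give
$$\frac d{dt}\log\|\Psi_t\|\le\frac12\int\big(\dot\lambda_t^2+p^2\lambda_t^2\big)dp+\frac\zeta2\dot\theta_t+\frac{CJ}u.$$
Let $\ell:=\log(\tau/u_0)$. Since $\ddot\lambda_t=p^2\lambda_t$, the first term integrates to
$$\frac12\int\lambda_\tau\dot\lambda_\tau\,dp=\frac{\kappa^2}8\ell+O(1).$$
Also $\theta_\tau=\kappa\ell+O(1)$. The same argument applies to $-B_t$, and hence
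$$\big\|e^{\pm B_\tau}e^{-\tau\widetilde H}\big\|\le C\exp\Big\{\Big(\frac{\kappa^2}8+\frac{\zeta\kappa}2+CJ\Big)\ell\Big\}.$$

For $S^+:=S^x+iS^y$, we have $S^+=e^{-\theta_\tau}e^{B_\tau}S^+e^{-B_\tau}$. Use this identity, the preceding bound, and the rotation invariance of $\widetilde H$. With our choice of $\kappa$, the result is
$$z(\tau):=\big\|e^{-\tau\widetilde H}S^ze^{-\tau\widetilde H}\big\|\le C(h_*\tau)^{-(1-\zeta)^2+CJ},\qquad\tau\ge1/h_*.\tag{4.23}$$
For $1/h_*\le\tau<u_0$, this bound follows from $z\le1/2$.

**(C) Improving the exponent.** Let $\Psi$ be a unit vector with $e_\Psi:=\langle\Psi,\widetilde H\Psi\rangle<\infty$. The spectral theorem gives $\|(1-e^{-\tau\widetilde H})\Psi\|\le\sqrt{\tau e_\Psi}$. Therefore
$$|\langle\Psi,S^z\Psi\rangle|\le z(\tau)+\sqrt{\tau e_\Psi},\qquad\text{and so}\qquad\Delta(h)\le hz(\tau)+h^2\tau/4.$$
Apply (4.23) with $\zeta=1-\delta$, taking $J$ so small that the exponent is at most $-\delta^2/2$. For $h\le h_*$, the choice $\tau=(hh_*)^{-1/2}$ gives
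$$\Delta(h)/h\le C(h/h_*)^{\delta^2/4}.$$
Thus $\Delta(h')\le h'/20$ for some $h'=c_\delta h_*$. A second application of (4.23), with $h'$ in place of $h_*$ and $\zeta=1/10$, gives
$$z(\tau)\le C(h'\tau)^{-3/4},\qquad\tau\ge1/h'.$$

**(D) Summation over time scales.** Set $\tau_k:=2^k/h'$ and
$$f_k:=\langle e^{-\tau_k\widetilde H}\Psi,S^ze^{-\tau_k\widetilde H}\Psi\rangle.$$
Then $f_k\to0$, and
$$|\langle\Psi,S^z\Psi\rangle-f_0|\le\sqrt{\tau_0e_\Psi},\qquad|f_k-f_{k+1}|\le2z(\tau_k)\sqrt{\tau_ke_\Psi}\le C2^{-k/4}\sqrt{e_\Psi/h'}.$$
Summing yields $|\langle\Psi,S^z\Psi\rangle|\le C\sqrt{e_\Psi/h'}$. By (2.1), $\Delta(h)\le Ch^2/h'$ for all $h$. ∎

### 4.3 Proof of Lemma 3.3

Apply Lemma 3.1(ii) with $\delta=1/256$ and $\omega=C_\delta T_K$, where we may assume $C_\delta\ge1$. Let $\Psi$ be a unit vector with $e_\Psi\le\omega/256$. After a global spin rotation, we may assume $\langle\Psi,S^z\Psi\rangle\ge0$. The bound on $H^{(1)}$ gives
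$$\langle\Psi,\mathcal N\Psi\rangle\le2e_\Psi/\omega+2\delta\le1/64.$$

Let $Q_>$ be the $z$-spin of the modes with $|\varepsilon|>\omega$, and define the unit vectors
$$\Phi_\pm:=\mp i\,e^{\pm i\pi(S^z+Q_>)}\Psi.$$
On the subspace $\mathcal N=0$, both unitaries act as $2S^z$. Hence $\|\Phi_+-2S^z\Psi\|\le1/4$, and
$$\operatorname{Re}\langle S^z\Psi,\Phi_+\rangle\ge3/8.\tag{4.24}$$

Next we bound the energy of $\Phi_+$. Write $V=V_0+V_1+V_2$ according to the degree in $\psi_<$ and $\psi_<^*$. Then $\|V_2\|\le C\omega$ and $H^{(2)}=H(0)+V_1+3V_2$. The bound on $H^{(2)}$ therefore gives
$$-\langle\Psi,V_1\Psi\rangle\le e_\Psi+C\omega.$$
By global rotation invariance, the two unitaries defining $\Phi_\pm$ act on $H(0)$ by multiplying $\psi_{<,\sigma}$ by the opposite phases $i\sigma$ and $-i\sigma$. The two transformed copies of $V_1$ cancel, so
$$e_{\Phi_+}+e_{\Phi_-}\le2e_\Psi-2\langle\Psi,V_1\Psi\rangle+C\omega\le4e_\Psi+C\omega.\tag{4.25}$$
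Both terms on the left are nonnegative.

For $0<t\le1/2$, use $\Psi+t\Phi_+$ as a trial vector in (2.1). Its squared norm is at most $9/4$. By (4.24), its unnormalized expectation of $S^z$ is at least $3t/4-t^2/2\ge t/2$. By (4.25), its unnormalized expectation of $\widetilde H$ is at most
$$\big(\sqrt{e_\Psi}+t\sqrt{4e_\Psi+C\omega}\,\big)^2.$$
Letting $e_\Psi\downarrow0$, we obtain
$$\tfrac94\Delta(h)\ge\tfrac12ht-Ct^2\omega,$$
where we may take $C\ge1$. For $h\le T_K$, the choice $t=h/(4C\omega)$ is admissible and gives $\Delta(h)\ge ch^2/T_K$. ∎
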